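\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Db}{\overline{D}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DA}{\mathcal D_A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Dom}{Dom}
\numberwithin{equation}{section}

\begin{document}
\title[The solution operator to $\db$ for arbitrary weights]
{The solution operator to $\db$ for arbitrary subharmonic weights
and an effective potential for magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

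\begin{abstract}
We characterize the subharmonic weights on $\C$ for which the canonical
solution operator to $\db$ is compact, and we estimate its singular values up to
an absolute constant. No regularity or doubling condition is imposed. The main
tool is a comparison, valid in every dimension, between the eigenvalues of a
magnetic Schr\"odinger operator and those of a non-magnetic one with an explicit
potential. We also give criteria in several complex variables.
\end{abstract}
\maketitle

\section{Introduction.}

\subsection{Background for regular weights}~

Let $\varphi$ be plurisubharmonic on $\C^n$, and let $L^2(\C^n,\varphi)$ be the
space of functions $f$ with $fe^{-\varphi}\in L^2(\C^n)$. In the complex
$$
L^2(\C^n,\varphi)\overset{\db}\longrightarrow L^2_{(0,1)}(\C^n,\varphi)
\overset{\db}\longrightarrow\dots\overset{\db}\longrightarrow
L^2_{(0,n)}(\C^n,\varphi)
$$
each operator has its maximal domain. We say that the canonical solution operator
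$S$ \emph{exists} if every closed $f\in L^2_{(0,1)}(\C^n,\varphi)$ equals $\db u$ for
some $u\in L^2(\C^n,\varphi)$. Then $Sf$ is the solution of least norm, and $S$
is bounded by the closed graph theorem.

For $n=1$, Haslinger and Helffer \cite[Theorem 2.3]{HH} proved that $S$ is
compact if and only if
\begin{equation}\label{mass}
\lim_{|z|\to\infty}\int_{B(z,1)}\Delta\varphi=+\infty,
\end{equation}
provided that $\Delta\varphi$ is in the reverse H\"older class $B_2$. Marzo and
Ortega-Cerd\`a \cite{MO} extended this to all weights for which $\Delta\varphi$
is a doubling measure, a setting which goes back to Christ \cite{Ch}. Schatten
classes are treated in \cite{CO} under the same assumption.

For $n\geq2$, it is sufficient that the lowest eigenvalue of the Levi matrix
$M_\varphi$ tend to infinity \cite[Theorem 5.2]{HH}. Berger and Haslinger
\cite{BH} showed that $\int_{B(z,1)}(\Delta\varphi)^2\to\infty$ is necessary for
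the complex Laplacian to have compact resolvent.

These questions are tied to the spectrum of the magnetic Laplacian $-\Delta_A$.
Explicit conditions for its discreteness are found in
\cite{AHS,I,HeMo,She,KS}; see also \cite{Po} for irregular fields. They either go
in one direction only or restrict the field. Kondratiev, Maz'ya and Shubin gave
necessary and sufficient conditions for all locally bounded $A$. These still
contain a magnetic variational problem: a local magnetic eigenvalue in
\cite{KMS1}, and an infimum over all gauges in \cite{KMS2}.

\subsection{The case of arbitrary weights}~

We remove every assumption on the subharmonic weight from the one-dimensional
theorem. The answer depends on the values \emph{modulo integers} of the measure
$\mu=\Delta\varphi/2\pi$, and we give it in two forms. Theorem \ref{main1} says
that the singular values of $S$ are comparable to those of
$(-\Delta+W_\varphi)^{-1/2}$, where $W_\varphi(z)$ is an integral of
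$\sin^2(\pi\mu(T))$ over the triangles $T$ with a vertex at $z$. Theorem
\ref{main2} is the direct replacement for \eqref{mass}. The mass of distant discs
must tend to infinity even after one discards integer amounts carried by continua
of small total capacity. Condition \eqref{mass} is always necessary, but it is not
sufficient. Indeed there is a smooth $\varphi$ such that the weight $t\varphi$,
$t>0$, has a compact solution operator exactly when $t$ is not an integer.

Theorem \ref{main1} comes from a result about all magnetic potentials
$A\in L^1_{loc}(\R^d)$ and all $V\geq0$. We define an explicit function $W_A$ and
show that the eigenvalues of $-\Delta_A+V$ and $-\Delta+W_A+V$ agree up to a factor
depending only on $d$ (Theorem \ref{magnetic}). This reduces discreteness of the
spectrum, for any magnetic field, to the non-magnetic problem solved by Molchanov
\cite{Mol,MS}.

For plurisubharmonic $\mathcal C^2$ weights on $\C^n$ we deduce a characterization
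in top degree, and in lower degrees when the Levi eigenvalues are comparable. We
also lower the exponent in the necessary condition of \cite{BH} from $2$ to $1$.
Finally we show, with no assumption on the eigenvalues, that a bounded $S$ is
compact as soon as it is compact on forms with holomorphic coefficients. In that
generality we do not obtain a condition in terms of $\varphi$ alone.

Unmarked integrals and norms refer to Lebesgue measure, and $B_R=B(0,R)$.

\section{Weights in one complex variable}

Let $\varphi\not\equiv-\infty$ be subharmonic on $\C$ and let
$\mu=\Delta\varphi/2\pi$. Writing $T(a,b,c)$ for the closed triangle with vertices
$a,b,c$, we set
\begin{equation}\label{Wphi}
W_\varphi(z)=\int_{\C}\int_{\C}
\frac{\sin^2\big(\pi\,\mu(T(z,z+\zeta,z+\eta))\big)}{(|\zeta|^2+|\eta|^2)^3}
\,d\zeta\,d\eta .
\end{equation}
The operator $-\Delta+W_\varphi$ is defined by its quadratic form. We denote by
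$\lambda_k(H)$ the $k$-th min-max value of a nonnegative operator $H$, so that $H$
has compact resolvent if and only if $\lambda_k(H)\to\infty$. We put
$a_k(S)=\inf\{\|S-R\|:\operatorname{rank}R<k\}$. For compact $S$ these are the
singular values.

\begin{theorem}\label{main1}
The operator $S$ exists if and only if $\lambda_1(-\Delta+W_\varphi)>0$. In that
case, with an absolute constant $C$,
$$
C^{-1}\lambda_k(-\Delta+W_\varphi)\le a_k(S)^{-2}\le C\lambda_k(-\Delta+W_\varphi),
\qquad k\ge1 .
$$
Moreover, $S$ exists and is compact if and only if $-\Delta+W_\varphi$ has compact
resolvent.
\end{theorem}

For the second criterion, $\capa$ denotes logarithmic capacity, so that a disc of
radius $r$ has capacity $r$; see \cite{R} for the potential theory used below. A
continuum is a compact connected set with more than one point.

\begin{definition}
For $0<\gamma<1$ let
$$
m_\gamma(z,r)=\inf\Big\{\mu\big(B(z,r)\setminus F\big)
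+\sum_j\dist\big(\mu(F_j),\Z\big)\Big\}.
$$
The infimum runs over all finite, possibly empty, families of disjoint continua
$F_j\subset B(z,2r)$ whose union $F$ satisfies $\capa F\le\gamma r$.
\end{definition}

\begin{theorem}\label{main2}
Fix $\gamma\in(0,1)$. The operator $S$ exists and is compact if and only if
\begin{equation}\label{crit}
\lim_{|z|\to\infty}m_\gamma(z,r)=+\infty\qquad\text{for every }r>0 .
\end{equation}
\end{theorem}

As in \cite{HH}, we conjugate by $e^{-\varphi}$ and work in $L^2(\C)$ with
$$
\Db=e^{-\varphi}\partial_{\bar z}e^{\varphi},\qquad
D=-e^{\varphi}\partial_ze^{-\varphi},\qquad
A=\nabla^\perp\varphi=(-\partial_y\varphi,\partial_x\varphi).
$$
Here $A\in L^p_{loc}$ for $p<2$. For any real vector field $A\in L^1_{loc}$ we write
$\nabla_A=\nabla-iA$ and
$$
\DA=\{u\in W^{1,1}\cap L^\infty\ :\ \operatorname{supp}u\text{ compact},\
\nabla_Au\in L^2\}.
$$
On $\DA$ we have the diamagnetic inequality $|\nabla|u||\le|\nabla_Au|$. In the
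present case we also have $|Du|^2\le\frac12|\nabla_Au|^2$.

\begin{lemma}\label{core}
Let $\mathcal E=e^\varphi C_0^\infty(\C)$. Then $\mathcal E\subset\DA$ and
\begin{equation}\label{KM1}
\|\nabla_Au\|^2+2\pi\int|u|^2\,d\mu\le4\|Du\|^2,\qquad u\in\mathcal E .
\end{equation}
The operator $\Db$ is closed and densely defined, $\mathcal E$ is a core for $\Db^*$,
and $\DA\subset\Dom\Db^*$ with $\Db^*=D$ on $\DA$.
\end{lemma}

\begin{proof}
For smooth $\varphi$, integration by parts gives equality in \eqref{KM1}. In general
let $\varphi_\eps=\varphi*\phi_\eps\downarrow\varphi$ be the usual radial
regularizations. For $u=e^\varphi g$ put $u_\eps=e^{\varphi_\eps}g$. The right hand
sides $4\int|\partial_zg|^2e^{2\varphi_\eps}$ converge to $4\|Du\|^2$. On the left,
$\nabla_{A_\eps}u_\eps\to\nabla_Au$ almost everywhere. Also
$\liminf|u_\eps|^2*\phi_\eps\ge|u|^2$ everywhere, because $e^{2\varphi}$ is
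subharmonic. Fatou's lemma gives \eqref{KM1}.

The set $Z=\{z:\mu(\{z\})\ge1/4\}$ is locally finite. By the Riesz decomposition and
Jensen's inequality, $e^{-\varphi}\in L^8_{loc}(\C\setminus Z)$. Hence $\Dom\Db$
contains the dense space $e^{-\varphi}C_0^\infty(\C\setminus Z)$. By the definition of
distributional derivatives, $\Db=(D|_{\mathcal E})^*$. So $\Db$ is closed and
$\mathcal E$ is a core for $\Db^*$.

Let $u\in\DA$ and $v\in\Dom\Db$. By ellipticity $e^\varphi v\in H^1_{loc}\subset
L^3_{loc}$. If $u$ vanishes near $Z$, then $e^{-\varphi}u\in W^{1,3/2}\cap L^8$ by
H\"older's inequality, and integration by parts gives
$\langle\Db v,u\rangle=\langle v,Du\rangle$. For general $u$, apply this to
$\chi_\eps u$, where $\chi_\eps$ cuts off an $\eps$-neighborhood of $Z$. The error
disappears in the limit because $u\nabla\chi_\eps\to0$ weakly in $L^2$.
\end{proof}

The next two proofs use Theorem \ref{magnetic} and Lemma \ref{count}, which are
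established independently in Section \ref{secmag}.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\mathcal S=\Db\,\Db^*$. With the notation \eqref{minmax}, Lemma \ref{core} gives
$$
\tfrac14\lambda_k(A,0)\le\lambda_k(\mathcal S)\le\tfrac12\lambda_k(A,0).
$$
By Stokes' formula and regularization, the circulation of $A$ around almost every
translate $T$ of a given triangle is $\pm2\pi\mu(T)$. Thus $W_\varphi$ agrees almost
everywhere with the function $W_A$ of \eqref{WA}. By Theorem \ref{magnetic},
$\lambda_k(\mathcal S)$ is comparable to $\lambda_k(-\Delta+W_\varphi)$.

Now $\Db$ is onto if and only if $\lambda_1(\mathcal S)>0$. In that case $S$ is
unitarily equivalent to $\Db^*\mathcal S^{-1}$, so $S^*S$ is equivalent to
$\mathcal S^{-1}$ and $a_k(S)^{-2}=\lambda_k(\mathcal S)$. Finally,
$-\Delta+W_\varphi$ is injective, so its first min-max value is positive whenever
its resolvent is compact.
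\end{proof}

We recall Caccioppoli's inequality, valid in any dimension: if $w\ge0$ is bounded and
subharmonic in $B_3$, then
\begin{equation}\label{cacc}
\int_{B_1}|\nabla w|^2\le C\sup_{B_3}w^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}]
By the preceding proof, we must show that \eqref{crit} is equivalent to
$\lambda_k(\mathcal S)\to\infty$.

\smallskip\noindent\emph{Necessity.}
Suppose $m_\gamma(z,r)<m$. We construct $u\in\DA\setminus\{0\}$ supported in $B(z,r)$
with $\|\nabla_Au\|\le C(m,\gamma)r^{-1}\|u\|$. If \eqref{crit} fails, this gives
infinitely many such functions with disjoint supports, so $\lambda_k(\mathcal S)$ is
bounded.

By scaling, assume $B(z,r)=B_1$. Choose an admissible family $(F_j)$, points
$z_j\in F_j$ and integers $n_j$ such that the signed measure
$$
\nu=\mu|_{B_1\setminus F}+\sum_j(\mu(F_j)-n_j)\delta_{z_j}
$$
has total variation less than $m$. Let $p_\pm\ge0$ be the Green potentials in $B_3$
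with $-\Delta p_\pm=2\pi\nu_\pm$. Then $\psi=\varphi+p_+-p_-$ is harmonic in
$B_1\setminus F$. The index of a closed curve $\Gamma\subset B_1\setminus F$ is
constant on each $F_j$ and vanishes outside $B_1$. Therefore
$$
\oint_\Gamma\nabla^\perp\psi=2\pi\int_F\operatorname{ind}_\Gamma\,d(\mu-\nu)
=2\pi\sum_jn_j\operatorname{ind}_\Gamma(z_j)\in2\pi\Z .
$$
So there is a single-valued function $e^{i\theta}$ on $B_1\setminus F$ with
$\nabla\theta=\nabla^\perp\psi$.

Let $U(\zeta)=\int\log|\zeta-\xi|\,d\nu_F(\xi)$, where $\nu_F$ is the equilibrium
measure of $F$. Continua are regular, so $U\le\log\gamma$ on $F$. Also $U\le\log5$ on
$B_3$, and the mean of $U$ on the circle $|\zeta|=s$ is at least $\log s$. Hence
$w=(U-\frac34\log\gamma)_+$ is subharmonic, vanishes near $F$, and has mean at least
$\frac14\log(1/\gamma)$ on these circles for $s\ge\gamma^{1/2}$. If $F$ is empty, take
$w=1$. Fix $\chi\in C_0^\infty(B_1)$ equal to $1$ for $|\zeta|\le\gamma^{1/4}$, and set
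$$
u=\chi\,w\,e^{i\theta}e^{-p_+-p_-}.
$$
Since $|A-\nabla\theta|\le|\nabla p_+|+|\nabla p_-|$, we have on $B_1$
$$
|\nabla_Au|\le C_\gamma\big(1+|\nabla w|+|\nabla e^{-p_+}|+|\nabla e^{-p_-}|\big).
$$
The functions $e^{-p_\pm}\le1$ are subharmonic, so \eqref{cacc} gives
$\|\nabla_Au\|\le C_\gamma$. On the other hand $\|\chi w\|\ge c_\gamma$ and
$\int_{B_1}(p_++p_-)\le Cm$. Jensen's inequality yields $\|u\|\ge c(m,\gamma)$.

\smallskip\noindent\emph{Sufficiency.}
Suppose that $\lambda_k(\mathcal S)$ is bounded. By Lemma \ref{core}, and Lemma
\ref{count} applied after a dilation, there are $\Lambda$ and nonzero functions
$u\in\mathcal E$, with supports tending to infinity, such that
$\|\nabla_Au\|^2\le\Lambda\|u\|^2$. Given $r$ and such a $u$, averaging over $z$ gives
a point $z$ with
$$
\int_{B(z,4r)}|\nabla_Au|^2\le\Lambda\int_{B(z,4r)}|u|^2\ne0 .
$$
We show that $m_\gamma(z,r)\le C$ if $r=r(\Lambda,\gamma)$ is small, which contradicts
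\eqref{crit}.

Rescale $B(z,r)$ to $B_1$, and normalize $|u|^2$ to have mean $1$ on $B_4$. By the
diamagnetic and Poincar\'e inequalities,
$$
\int_{B_4}\big(|\nabla_Au|^2+(|u|-1)^2\big)\le C\Lambda r^2 .
$$
The set $\{|u|<1/2\}$ is open, as $|u|$ is upper semicontinuous. Let $K$ be a compact
subset of it contained in $\overline{B_2}$, and fix $\chi\in C_0^\infty(B_4)$ equal to
$1$ on $B_3$. The function $2\chi(1-|u|)\in H^1_0(B_4)$ exceeds $1$ near $K$, and the
Green function of $B_4$ is at most $\log(8/|\zeta-\xi|)$. Hence
$2\pi/\log(8/\capa K)\le C\Lambda r^2$. We fix $r$ with $\Lambda r^2\le1$, so small that
this forces $\capa K\le\min(\gamma,1/5)$.

Let $\Omega_j$ be the components of $\{|u|<1/2\}$ which meet $B_1$. They lie in $B_2$,
because an arc of diameter at least $1$ has capacity at least $1/4$. We now replace
$u$ by $\chi u$, which leaves the $\Omega_j$ unchanged, and write $u=e^\varphi g$. Then
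$\|Du\|\le C$. With $O=\{|u|<1/4\}$, \eqref{KM1} gives
\begin{equation}\label{outside}
\mu(\C\setminus O)\le C .
\end{equation}
Choose $N$ and continua $F_j\subset\Omega_j$, $j\le N$, with
$\mu(\bigcup_j\Omega_j\setminus F)\le1$. This family is admissible and
$\mu(B_1\setminus F)\le C$. It remains to bound
$\sum_{j\le N}\dist(\mu(\Omega_j),\Z)$.

Let $u_\eps=e^{\varphi_\eps}g$ as before. Take a smooth $\kappa$ with values in $[0,1]$,
equal to $1$ on $[0,1/4]$ and to $0$ on $[1/3,\infty)$. Since
$|u_\eps|\ge|u|\ge1/2$ on $\partial\Omega_j$, the function
$\eta=\eta_{j,\eps}=1_{\Omega_j}\kappa(|u_\eps|)$ belongs to $C_0^\infty(\Omega_j)$. With
$\theta=\arg g$ and $A_\eps$ viewed as a $1$-form,
$$
2\pi\int\eta\,d\mu_\eps=\int d\eta\wedge(d\theta-A_\eps)-\int d\eta\wedge d\theta .
$$
The last integral lies in $2\pi\Z$ by the coarea formula, because the winding number
of $g$ along $\{\eta=t\}$ is the same for all regular values $t\in(0,1)$. Moreover
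$$
|\nabla_{A_\eps}u_\eps|^2=|\nabla|u_\eps||^2+|u_\eps|^2|d\theta-A_\eps|^2,
$$
and $|u_\eps|\ge1/4$ on the support of $d\eta$. So for small $\eps$,
$$
\sum_{j\le N}\dist\Big(\int\eta_{j,\eps}\,d\mu_\eps,\Z\Big)
\le C\|\nabla_{A_\eps}u_\eps\|^2\le C .
$$
Along a sequence $\eps\to0$, the measures $\eta_{j,\eps}\mu_\eps$ converge weakly to
measures $\nu_j$ with $\sum\nu_j\le\mu$ and $\sum\dist(\nu_j(\C),\Z)\le C$. On a compact
subset of $O$ we have $\eta_{j,\eps}=1_{\Omega_j}$ for small $\eps$, and $1_{\Omega_j}$
is locally constant in $O$. Thus $\nu_j=\mu|_{\Omega_j}$ in $O$, and
$\sum|\nu_j(\C)-\mu(\Omega_j)|\le2\mu(\C\setminus O)$. We conclude by \eqref{outside}.
\end{proof}

\begin{rem}
Removing a set of small capacity and changing gauge outside it is the scheme of
\cite{KMS2}. Here the positivity of $\mu$ allows us to eliminate the gauge. The winding
number argument is akin to the Jacobian estimates of Ginzburg--Landau theory \cite{JS}.
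For unweighted planar domains, closed range of $\db$ is characterized by logarithmic
capacity in \cite{GLR}.
\end{rem}

\begin{rem}
Taking $F=\emptyset$ shows that \eqref{mass} is necessary for every weight. Suppose
conversely that $\mu$ is doubling and satisfies \eqref{mass}. Choose $r=r(z)$ with
$\mu(B(z,r))\le1/2<\mu(B(z,2r))$. Then $r(z)\to0$ as $|z|\to\infty$. A triangle in
$B(z,r)$ containing a disc of radius $r/10$ has mass in $[c,1/2]$, so
$W_\varphi(z)\ge c\,r(z)^{-2}\to\infty$. We recover the criteria of \cite{HH} and
\cite{MO}.
\end{rem}

The next example shows that no general criterion can be monotone in $\Delta\varphi$. It
uses the Aharonov--Bohm effect in the manner of Christ and Fu \cite{ChF}.

\begin{prop}
There is a smooth subharmonic $\varphi$, with $\mu(B(z,r))\to\infty$ as $|z|\to\infty$
for every $r>0$, such that the weight $t\varphi$, $t>0$, has a compact canonical
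solution operator if and only if $t\notin\Z$.
\end{prop}

\begin{proof}
For $\ell\in\Z^2$ put $N=10+|\ell_1|+|\ell_2|$ and divide $\ell+[0,1]^2$ into $N^2$ equal
squares. At the center of each, place a smooth bump of mass $1$ carried by a closed
disc of radius $e^{-N^3}$. Let $\mu$ be the sum of the bumps and solve
$\Delta\varphi=2\pi\mu$.

If $t\in\Z$, take for $F_j$ the discs meeting $B(z,1)$. By subadditivity of
$1/\log(4/\capa)$ we have $1/\log(4/\capa F)\le C/|z|$. So $m_\gamma(z,1)=0$ for the
weight $t\varphi$ when $|z|$ is large.

Let $t\notin\Z$, let $Q$ be one of the squares of side $1/N$, and let $z\in Q$ be at
distance at least $1/(4N)$ from its center. The pairs $(\zeta,\eta)$ for which
$T(z,z+\zeta,z+\eta)$ lies in $Q$ and contains the central disc have measure at least
$cN^{-4}$. Hence $W_{t\varphi}\ge cN^2\sin^2\pi t$ on half of $Q$. By Poincar\'e's
inequality, the lowest Neumann eigenvalue of $-\Delta+W_{t\varphi}$ on $Q$ is at least
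$c_tN^2$. So this operator has compact resolvent.
\end{proof}

\section{A general criterion of compact resolvent}\label{secmag}

\subsection{The effective potential}~

Let $d\ge2$ and let $A\in L^1_{loc}(\R^d,\R^d)$ be Borel. Put
$$
\tau(x,y)=\exp\Big(-i\int_0^1A(x+t(y-x))\cdot(y-x)\,dt\Big),
$$
with $\tau=1$ on the null set where the integral does not converge absolutely. Set
$$
h(x,y,z)=|\tau(x,y)\tau(y,z)\tau(z,x)-1|=2|\sin(\Phi/2)|,
$$
where $\Phi$ is the magnetic flux through the triangle $xyz$. These phase factors are
familiar from the magnetic Weyl calculus \cite{MP}. We define
\begin{equation}\label{WA}
W_A(x)=\frac14\int_{\R^d}\int_{\R^d}
\frac{h(x,x+y,x+z)^2}{(|y|^2+|z|^2)^{d+1}}\,dy\,dz .
\end{equation}
For measurable $V:\R^d\to[0,\infty]$ let
\begin{equation}\label{minmax}
q(u)=\int\big(|\nabla_Au|^2+V|u|^2\big),\qquad
\lambda_k(A,V)=\inf_{\substack{E\subset\DA\\ \dim E=k}}\
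\sup_{u\in E\setminus\{0\}}\frac{q(u)}{\|u\|^2}.
\end{equation}
If $A\in L^2_{loc}$, these are the usual min-max values of $-\Delta_A+V$.

\begin{theorem}\label{magnetic}
There is a constant $C$, depending only on $d$, such that for all $A$, $V$ and $k$,
$$
C^{-1}\lambda_k(0,W_A+V)\le\lambda_k(A,V)\le C\lambda_k(0,W_A+V).
$$
In particular, $-\Delta_A+V$ has compact resolvent, or is strictly positive, if and
only if $-\Delta+W_A+V$ has the same property.
\end{theorem}

In this section all constants depend only on $d$. We shall use the following
consequence of Poincar\'e's inequality on a unit cube $Q$:
\begin{equation}\label{poinc}
\|\rho-1\|_{L^2(Q)}\le C\|\nabla\rho\|_{L^2(Q)}\qquad
\text{if }\rho\ge0\text{ and }\|\rho\|_{L^2(Q)}=1 .
\end{equation}
We denote by $\chi_Q\in C_0^\infty(Q)$ a translate of a fixed function with values in
$[0,1]$ which equals $1$ on the concentric cube of side $1/2$.

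\subsection{A Hardy inequality}~

For a planar Aharonov--Bohm field of flux $2\pi\alpha$ one finds
$W_A=c\sin^2(\pi\alpha)|x|^{-2}$. Thus, up to the constant, the next result extends the
inequality of Laptev and Weidl \cite{LW} to all fields.

\begin{prop}\label{hardy}
For $u\in\DA$ we have $\int W_A|u|^2\le C\|\nabla_Au\|^2$.
\end{prop}

Put $\Theta(a,b)=\min(ab,b^3/a)$ for $a>0$, and $\Theta(0,b)=0$. Splitting the integral
at $s=a/b$ gives
\begin{equation}\label{theta}
\int_0^\infty\Theta(a,sb)\,\frac{ds}{s^3}\le2b^2 .
\end{equation}

\begin{lemma}\label{path}
Let $v:[0,1]\to\C$ be absolutely continuous with $|v(0)|=|v(1)|$. Let
$j=\operatorname{Im}(\bar vv')/|v|$, with $j=0$ where $v=0$. Then
$$
|v(1)-v(0)|^2\le2\Big|\int_0^1j\Big|^2+C\int_0^1\Theta(|v|,|v'|).
$$
\end{lemma}

\begin{proof}
By homogeneity we may assume $v(0)=1$. The left side is at most $4$, so we may also
assume that $I=\int_0^1\Theta(|v|,|v'|)$ is small. Let $[0,T]$ be the largest initial
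interval on which $|v-1|\le1/2$. There $\Theta\ge\frac12\min(|v'|,|v'|^3)$, so
$$
L:=\int_0^T|v'|\le2I+(2I)^{1/3}\le2I^{1/3}<1/2 .
$$
Hence $T=1$. Write $v=|v|e^{i\theta}$ with $\theta(0)=0$. Then $j=|v|\theta'$ and
$$
|v(1)-1|\le|\theta(1)|\le\Big|\int j\Big|+\int\big|1-|v|\big|\,|\theta'|
\le\Big|\int j\Big|+2L^2 .
$$
Since $L^4\le16I$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hardy}]
In \eqref{WA} write $(y,z)=s\omega$ with $\omega=(\omega_1,\omega_2)\in S^{2d-1}$. The
weighted measure becomes $s^{-3}ds\,d\omega$. Let $\gamma=\gamma_\omega:[0,1]\to\R^d$ run
through $0,\omega_1,\omega_2,0$, affinely on each third of $[0,1]$, so that
$|\gamma'|\le5$. Put $J=\operatorname{Im}(\bar u\nabla_Au)/|u|$, with $J=0$ where $u=0$.

Fix $(s,\omega)$. Since $u\in W^{1,1}$, for almost every $x$ the function
$$
v(t)=u(x+s\gamma(t))\exp\Big(-is\int_0^tA(x+s\gamma)\cdot\gamma'\Big)
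$$
has an absolutely continuous representative with the indicated values at $0$ and $1$.
Lemma \ref{path} bounds $h(x,x+s\omega_1,x+s\omega_2)^2|u(x)|^2$ by
$$
2s^2\Big|\int_0^1J(x+s\gamma)\cdot\gamma'\,dt\Big|^2
+C\int_0^1\Theta\big(|u|,5s|\nabla_Au|\big)(x+s\gamma)\,dt .
$$
We integrate against $s^{-3}dx\,ds\,d\omega$. By \eqref{theta}, the second term
contributes at most $C\|\nabla_Au\|^2$. By Plancherel's theorem, the first contributes
at most
$$
C\int|\widehat J(\xi)|^2\int_0^\infty\int_{S^{2d-1}}|k_\omega(s\xi)|^2\,
d\omega\,\frac{ds}s\,d\xi,\qquad
k_\omega(\xi)=\int_0^1e^{i\xi\cdot\gamma}\gamma'\,dt .
$$
As $\gamma$ is closed, $|k_\omega(\xi)|\le C|\xi|$. Integration over each side gives
$|k_\omega(\xi)|\le C\sum_e\min(1,|\xi\cdot e|^{-1})$, where $e$ runs through
$\omega_1,\omega_2,\omega_2-\omega_1$. Hence
$\int|k_\omega(\xi)|^2d\omega\le C\min(|\xi|^2,|\xi|^{-1/2})$. The first term therefore
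contributes at most $C\|J\|^2\le C\|\nabla_Au\|^2$.
\end{proof}

\subsection{Construction of a gauge}~

For the opposite direction we must attach a phase to a given modulus.

\begin{prop}\label{gauge}
There is $\eps>0$ with the following property. Let $Q$ be a unit cube and let
$0\le\rho\in H^1(Q)$ satisfy
$$
\int_Q\rho^2=1,\qquad\int_Q\big(|\nabla\rho|^2+(W_A+V)\rho^2\big)\le\eps .
$$
Then there is $u\in\DA\setminus\{0\}$, supported in $Q$, with $q(u)\le C\|u\|^2$.
\end{prop}

We use a covariant form of the description of $H^1$ by second differences
\cite[Chapter V]{St}. Let $(T_yu)(x)=\tau(x,x+y)u(x+y)$ and $\delta_y=T_y+T_{-y}-2$.

\begin{lemma}\label{second}
Let $u$ be bounded with compact support. Then $u\in\DA$ if and only if
$\int\|\delta_yu\|^2|y|^{-d-2}dy$ is finite, and in that case the integral equals
$c_d\|\nabla_Au\|^2$.
\end{lemma}

\begin{proof}
Write $y=se$ with $|e|=1$. On almost every line $x+\R e$ the potential $A$ is locally
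integrable. Put $w(t)=\tau(x,x+te)u(x+te)$. Then
$|\delta_{se}u(x+te)|=|w(t+s)+w(t-s)-2w(t)|$. By Plancherel's theorem, the integral of
the square of this against $s^{-3}dt\,ds$ is $c\int|w'|^2$, and it is infinite unless
$w\in H^1(\R)$. So if the integral in the statement is finite, then
$\partial_eu-i(A\cdot e)u\in L^2$, and hence $\partial_eu\in L^1$, for almost every $e$.
Thus $u\in\DA$. For $u\in\DA$ we have $|w'|=|e\cdot\nabla_Au|$, and we integrate over the
lines and over $e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauge}]
Let $\sigma=\chi_Q\min(2\rho,1)$. Then $0\le\sigma\le1$ and
\begin{equation}\label{sigma}
\int\big(|\nabla\sigma|^2+(1+W_A+V)\sigma^2\big)\le C .
\end{equation}
By \eqref{poinc} and Chebyshev's inequality, the set
$G=\{\sigma=1,\ W_A\le\sqrt\eps\}$ has measure at least $2^{-d-1}$ if $\eps$ is small.
Fix $x_0\in G$.

\smallskip\noindent\emph{Step 1: averaging at finer and finer scales.}
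Let $\phi\in C_0^\infty(B_1)$ be even and nonnegative with integral $1$, and let
$\phi_k=2^{kd}\phi(2^k\cdot)$. Define
$$
v_0(y)=\tau(y,x_0),\qquad v_k(y)=\int\phi_k(y-z)\tau(y,z)v_{k-1}(z)\,dz .
$$
Then $|v_k|\le1$. Fix $x$ and pass to the radial gauge at $x$ by setting
$\tilde v_k(y)=\tau(x,y)v_k(y)$. Define $e_k$ by
$$
\tilde v_0=v_0(x)+e_0,\qquad\tilde v_k=\phi_k*\tilde v_{k-1}+e_k\quad(k\ge1).
$$
We have $|e_k|\le2$, $e_k(x)=0$, and
$$
|e_0(y)|=h(x_0,x,y),\qquad|e_k(y)|\le\int\phi_k(y-z)h(x,y,z)\,dz\quad(k\ge1).
$$
Put $b_k(x)^2=2^{kd}\int_{B(x,2^{1-k})}|e_k|^2$ and $N(x)^2=\sum_{k\ge0}4^kb_k(x)^2$. Each
$b_k$ is bounded by $C$. For $k\ge1$, $b_k^2$ is at most $C2^{2kd}$ times the integral
of $h(x,y,z)^2$ over $y,z\in B(x,3\cdot2^{-k})$. Summing over $k$, we get
\begin{equation}\label{N}
N^2\le b_0^2+CW_A,\qquad\text{and also}\qquad
\int_Qb_0^2\le CW_A(x_0)\le C\sqrt\eps .
\end{equation}

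\smallskip\noindent\emph{Step 2: pointwise estimates.}
Iterating the recursion gives
$$
\tilde v_k=v_0(x)+p_k+e_k,\qquad p_k=\sum_{j<k}\phi_k*\dots*\phi_{j+1}*e_j .
$$
The kernel $\phi_k*\dots*\phi_{j+1}$ is supported in $B(0,2^{-j})$, and its derivatives
of order $m\le2$ are bounded by $C2^{j(d+m)}$. Hence
$|\nabla^mp_k|\le C\sum_{j<k}2^{jm}b_j$ on $B(x,2^{-k})$. Put
$$
\alpha_k=\sum_{j\le k}2^{j-k}b_j,\qquad\beta_k=\sum_{j\le k}4^{j-k}b_j .
$$
Since $T_yv_k(x)=\tilde v_k(x+y)$, we have for $|y|\le2^{-k}$
\begin{align*}
|T_yv_k-v_k|(x)&\le C\alpha_k+|e_k(x+y)|,\\
|\delta_yv_k|(x)&\le C\beta_k+|e_k(x+y)|+|e_k(x-y)| .
\end{align*}
As $\phi$ is even, $v_{k+1}-v_k=\frac12\int\phi_{k+1}(y)\delta_yv_k\,dy$, so
$|v_{k+1}-v_k|\le C\beta_k$. Young's inequality for sequences, applied to $(2^jb_j)$ in
$\ell^2$ and to $(2^{j/2}b_j)$ in $\ell^4$, gives
$$
\sum4^k\beta_k^2\le CN^2,\qquad\sum4^k\alpha_k^4\le C\sum4^jb_j^4\le CN^2 .
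$$
Thus $v(x)=\lim v_k(x)$ exists where $N(x)<\infty$. We put $v=0$ elsewhere. One more
application of Young's inequality gives $\sum4^k|v-v_k|^2\le CN^2$. With
$Y_k=\{2^{-k-1}<|y|\le2^{-k}\}$, we conclude that at every point $|v|\ge1-CN$ and
\begin{equation}\label{pointwise}
\sum_{k\ge0}\int_{Y_k}\big(|\delta_yv_k|^2+|T_yv_k-v_k|^4+|v-v_k|^2\big)
\frac{dy}{|y|^{d+2}}\le CN^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: the test function.}
Let $f=\sigma^2$ and $u=fv$. By \eqref{N}, $\int_GN^2\le C\sqrt\eps$, so $\|u\|\ge c>0$
for small $\eps$. By \eqref{sigma}, $\int V|u|^2\le C$. It remains to bound the integral
in Lemma \ref{second}. The region $|y|>1$ contributes at most $C\|u\|^2\le C$.

For $y\in Y_k$ write $u=fv_k+f(v-v_k)$. Since $T_y$ is unitary,
$\|\delta_y(f(v-v_k))\|\le4\|\sigma(v-v_k)\|$. With $f_\pm(x)=f(x\pm y)$, and likewise
for $\sigma$,
$$
\delta_y(fv_k)=f\delta_yv_k+(f_++f_--2f)v_k+\sum_\pm(f_\pm-f)(T_{\pm y}v_k-v_k).
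$$
If $a=|\sigma_\pm-\sigma|$ and $t=|T_{\pm y}v_k-v_k|\le2$, then
$|f_\pm-f|\,t\le(2\sigma a+a^2)t\le3a^2+\sigma^2t^2$. We now use \eqref{pointwise}, and
Lemma \ref{second} with $A=0$ for $f$, to obtain
$$
\int\frac{\|\delta_yu\|^2}{|y|^{d+2}}\,dy\le C\Big(1+\int\sigma^2N^2+\|\nabla f\|^2
+\iint\frac{|\sigma(x+y)-\sigma(x)|^4}{|y|^{d+2}}\,dx\,dy\Big).
$$
The second and third terms are bounded by \eqref{sigma} and \eqref{N}. For the last, let
$g$ be the Hardy--Littlewood maximal function of $|\nabla\sigma|$. Almost everywhere,
$$
|\sigma(x+y)-\sigma(x)|\le\min\big(1,\,C|y|(g(x)+g(x+y))\big).
$$
Since $\int\min(1,a|y|)^4|y|^{-d-2}dy=Ca^2$, the last term is at most
$C\|g\|^2\le C\|\nabla\sigma\|^2\le C$.
\end{proof}

\subsection{Counting eigenvalues}~

Let $q_Q$ be the form $q$ with the integration restricted to $Q$.

\begin{lemma}\label{count}
Let $\eps>0$ be small enough, and let $E\subset\DA$ be a $k$-dimensional space with
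$q(u)<\eps\|u\|^2$ for $u\in E\setminus\{0\}$. Then there are $k$ distinct cubes $Q$ of
the unit lattice, and functions $u_Q\in E$, such that
$$
\|u_Q\|_{L^2(Q)}=1,\qquad q_Q(u_Q)<\eps,\qquad q(\chi_Qu_Q)\le C,\qquad
\|\chi_Qu_Q\|\ge C^{-1}.
$$
\end{lemma}

\begin{proof}
We claim that each form $q_Q-\eps\|\cdot\|^2_{L^2(Q)}$ has at most one negative
direction on $E$. Otherwise there are $u_1,u_2\in E$, orthonormal in $L^2(Q)$, with
$q_Q(u_i)<\eps$. By \eqref{poinc}, $\int_Q|u_1u_2|\ge1-C\sqrt\eps$. But $u_1\bar u_2$ has
mean zero on $Q$, and its gradient $\bar u_2\nabla_Au_1+u_1\overline{\nabla_Au_2}$ has
$L^1(Q)$ norm at most $2\sqrt\eps$. For small $\eps$ this contradicts Poincar\'e's
inequality in $L^1$.

The sum of these forms over all $Q$ is negative definite on $E$. So at least $k$ of them
have a negative direction $u_Q$, which we normalize. The bounds for $\chi_Qu_Q$ follow
from Leibniz' rule and \eqref{poinc}.
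\end{proof}

\begin{proof}[Proof of Theorem \ref{magnetic}]
Fix a small $\eps$. If $\lambda_k(A,V)<\eps$, apply Lemma \ref{count}. The $k$ functions
$|\chi_Qu_Q|$ have disjoint supports, so Proposition \ref{hardy} and the diamagnetic
inequality give $\lambda_k(0,W_A+V)\le C$.

If $\lambda_k(0,W_A+V)<\eps$, apply Lemma \ref{count} to the pair $(0,W_A+V)$, and then
Proposition \ref{gauge} to each $\rho=|u_Q|$. This gives $\lambda_k(A,V)\le C$.

Finally, replacing $A$ and $V$ by $rA(r\,\cdot)$ and $r^2V(r\,\cdot)$ replaces $W_A$ by
$r^2W_A(r\,\cdot)$ and multiplies both min-max values by $r^2$. The two implications,
for all $r>0$, prove the theorem.
\end{proof}

\section{The Laplacian in several complex variables}

From now on $\varphi$ is a plurisubharmonic $\mathcal C^2$ function on $\C^n$. Let
$\Db=e^{-\varphi}\db e^\varphi$, and let $\square^{(0,q)}_\varphi$ be the operator on
$L^2_{(0,q)}(\C^n)$ with quadratic form $\mathcal Q(u)=\|\Db u\|^2+\|\Db^*u\|^2$. We put
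$$
A=(-\partial_{y_1}\varphi,\partial_{x_1}\varphi,\dots,
-\partial_{y_n}\varphi,\partial_{x_n}\varphi),\qquad W_\varphi=W_A .
$$
Smooth compactly supported forms are a core for $\mathcal Q$. For such forms $u$ and
functions $v$ one has (see \cite{HH,BH})
\begin{gather}
\mathcal Q(u)=\sideset{}{'}\sum_{|J|=q}\|\Db u_J\|^2
+2\sideset{}{'}\sum_{|K|=q-1}\sum_{j,k}\int
\frac{\partial^2\varphi}{\partial z_j\partial\bar z_k}\,u_{jK}\overline{u_{kK}},
\label{KM}\\
4\|\Db v\|^2=\|\nabla_Av\|^2-\int\Delta\varphi\,|v|^2 .\label{scalar}
\end{gather}
Let $s_q$ be the sum of the $q$ lowest eigenvalues of $M_\varphi$, so that
$s_n=\Delta\varphi/4$.

\begin{theorem}\label{several}
Let $1\le q\le n$.
\begin{enumerate}
\item If $\square^{(0,q)}_\varphi$ has compact resolvent, then so has
$-\Delta+W_\varphi$, and $\int_{B(z,r)}\Delta\varphi\to\infty$ as $|z|\to\infty$, for
every $r>0$.
\item Suppose that $q=n$ or, more generally, that $s_q\ge t\Delta\varphi-C_0$ for some
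constants $t>0$ and $C_0$. Then $\square^{(0,q)}_\varphi$ has compact resolvent if and
only if $-\Delta+W_\varphi$ has.
\end{enumerate}
\end{theorem}

\begin{proof}
We compare with $-\Delta_A$, as in \cite[Theorem 5.6]{HH}. The last term of \eqref{KM}
lies between $2\int s_q|u|^2$ and $\frac12\int\Delta\varphi|u|^2$. So \eqref{scalar}
gives $\mathcal Q(u)\le\frac12\sum'\|\nabla_Au_J\|^2$. Under the assumption of (2), where
we may take $t\le1/8$, it also gives
$$
\mathcal Q(u)\ge2t\sideset{}{'}\sum\|\nabla_Au_J\|^2-2C_0\|u\|^2 .
$$
Theorem \ref{magnetic} now proves (2) and the first assertion of (1).

For the last assertion it is enough, after scaling, to assume
$\int_{B_3}\Delta\varphi\le m$ and to find $v\ne0$ supported in $B_1$ with
$\|\nabla_Av\|\le C(m)\|v\|$. In real coordinates write
$dA=\sum_{j<k}b_{jk}\,dx_j\wedge dx_k$. Plurisubharmonicity gives
$|b_{jk}|\le C\Delta\varphi$. Let $p^\pm_{jk}\ge0$ be the Green potentials in $B_3$ with
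$-\Delta p^\pm_{jk}=(b_{jk})_\pm$, and let $p$ be the sum of all of them. Then
$\int_{B_3}p\le Cm$.

The form $\Pi=\sum(p_{jk}^+-p_{jk}^-)\,dx_j\wedge dx_k$ satisfies $(dd^*+d^*d)\Pi=dA$, so
$d\Pi$ is harmonic. Hence the closed form $d^*d\Pi$ is bounded by $Cm$ on $B_2$, and has
there a primitive $A'$ bounded by $Cm$. Consequently $A=d^*\Pi+A'+d\theta$ on $B_2$ for
some real function $\theta$. With a fixed nonzero $\chi\in C_0^\infty(B_1)$, put
$v=\chi e^{i\theta-p}$. Then
$|\nabla_Av|\le C\big(1+m+\sum|\nabla e^{-p_{jk}^\pm}|\big)$. We conclude by
\eqref{cacc} and Jensen's inequality, as in the proof of Theorem \ref{main2}.
\end{proof}

\section{The case of forms with holomorphic coefficients}

Let $A^2_{(0,1)}(\C^n,\varphi)$ be the space of forms in $L^2_{(0,1)}(\C^n,\varphi)$ with
entire coefficients. For decoupled weights, the failure of compactness is detected on
this space in \cite[Section 6]{HH}. We show that this is always so. The analogue for
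bounded convex domains is due to Fu and Straube \cite{FS}.

\begin{theorem}\label{holo}
For a plurisubharmonic $\mathcal C^2$ function $\varphi$ on $\C^n$ the following are
equivalent:
\begin{enumerate}
\item $\square^{(0,1)}_\varphi$ has compact resolvent;
\item $S$ exists and is compact;
\item $S$ exists and its restriction to $A^2_{(0,1)}(\C^n,\varphi)$ is compact.
\end{enumerate}
\end{theorem}

In particular, Theorem \ref{several} with $q=1$ is a statement about $S$.

We keep the letter $S$ for the conjugated operator, and let $P$ be the orthogonal
projection of $L^2(\C^n)$ onto $\mathcal H=\ker\Db$, acting on forms componentwise.
Suppose that $S$ exists. For a smooth compactly supported $(0,1)$-form $u$ we have
$u_j-Pu_j=S\Db u_j$ and $\|Pu\|^2=\langle\Db^*u,SPu\rangle$. With \eqref{KM} this gives
\begin{equation}\label{gap}
\|u\|^2\le2\|S\|^2\mathcal Q(u).
\end{equation}

We need a uniform Runge theorem. A related localization of Hankel operators on bounded
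domains appears in \cite{Sa}.

\begin{lemma}\label{runge}
Suppose that $S$ exists, and let $0<r\le1$ and $\eps>0$. There is $K$ such that for all
$b\in\C^n$ and $v\in C_0^\infty(\C^n)$ some $f\in\mathcal H$ satisfies
$$
\|v-f\|_{B(b,r)}\le10r\|\Db v\|_{B(b,3r)}+\eps\|v\|_{B(b,3r)},\qquad
\|f\|\le K\|v\|_{B(b,3r)}.
$$
Here $\|\cdot\|_B$ is the norm of $L^2(B)$.
\end{lemma}

\begin{proof}
We begin with an Agmon estimate \cite{Ag}. Let $g$ be a closed form vanishing on
$B(b,R)$, with $R\ge1$. Put $w=(\square_\varphi^{(0,1)})^{-1}g$ and
$\psi=\delta(R-|z-b|)_+$. Then
$$
\mathcal Q(e^\psi w)-C\delta^2\|e^\psi w\|^2\le
\operatorname{Re}\mathcal Q(w,e^{2\psi}w)\le\|g\|\,\|e^\psi w\| .
$$
For small $\delta$, \eqref{gap} gives
$\mathcal Q(e^\psi w)+\|e^\psi w\|^2\le C\|g\|^2$. Since $Sg=\Db^*w$,
\begin{equation}\label{agmon}
\|Sg\|_{B(b,1)}\le Ce^{-\delta R}\|g\|,
\end{equation}
with $C$ and $\delta$ independent of $b$ and $R$.

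Let $\varrho=1+|z-b|^2/r^2$. H\"ormander's theorem \cite[Theorem 4.4.2]{H}, after
scaling, reads as follows. On a pseudoconvex open set, for $N\ge0$ and closed $g$, the
equation $\Db w=g$ has a solution with
$\int|w|^2\varrho^{-N-2}\le r^2\int|g|^2\varrho^{-N}$.

Assume $\|v\|_{B(b,3r)}=1$, and let $f_1$ be the projection of $v$ onto the kernel of
$\Db$ in $L^2(B(b,3r))$. The case $N=0$ gives
$\|v-f_1\|_{B(b,3r)}\le10r\|\Db v\|_{B(b,3r)}$. Take $\chi\in C_0^\infty(B(b,3r))$ equal
to $1$ on $B(b,2r)$, with $|\nabla\chi|\le C/r$. Solve $\Db w=f_1\db\chi$ on $\C^n$ with
$\int|w|^2\varrho^{-N-2}\le C5^{-N}$. Then $\|w\|_{B(b,r)}^2\le C(2/5)^N$, and we fix $N$
so that $\|w\|_{B(b,r)}\le\eps/2$.

The function $f_2=\chi f_1-w$ satisfies $\Db f_2=0$ and
$\|f_2\|_{B(b,2R)}\le C_{N,r}R^{N+2}$. Let $\chi_R\in C_0^\infty(B(b,2R))$ be a standard
cutoff equal to $1$ on $B(b,R)$, and put
$$
f=P(\chi_Rf_2)=\chi_Rf_2-S(f_2\db\chi_R).
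$$
By \eqref{agmon}, $\|f-f_2\|_{B(b,r)}\le\eps/2$ for a large $R$ independent of $b$
and $v$. This $f$ has both properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holo}]
Assume (1), and let $\mathcal Q(u)=0$. By \eqref{KM}, $\Db u_k=0$ for each $k$. Together
with $\Db^*u=0$ this gives $\sum_j\partial_{z_j}(u_j\bar u_k)=0$. Test against
$z_k\chi(z/R)$, with $\chi\in C_0^\infty$ equal to $1$ near $0$, and let $R\to\infty$. We
get $u_k=0$. So $\square_\varphi^{(0,1)}$ has a compact inverse $N_\varphi$. On closed
forms $S=\Db^*N_\varphi$ and $\|Sg\|^2\le\langle N_\varphi g,g\rangle$, as in
\cite[Theorem 3.1]{HH}. This proves (2), which clearly implies (3).

Assume that (3) holds and (1) fails. By Persson's theorem (see \cite{Ag}) there are
$\Lambda$ and nonzero smooth compactly supported forms $u$, with supports tending to
infinity, such that $\mathcal Q(u)\le\Lambda\|u\|^2$. Put $L=6^{2n}(1+2\Lambda)$, and fix
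$r$ and $\eps$ with $(10r+\eps)L\le1/2$. By \eqref{KM} and averaging over $b$, we find
for each $u$ a point $b$ such that, after normalization,
$$
\int_{B(b,r/2)}|u|^2=1,\qquad
\int_{B(b,3r)}\Big(|u|^2+|\Db^*u|^2+\sum_j|\Db u_j|^2\Big)\le L .
$$
Lemma \ref{runge} gives a form $f$ with coefficients in $\mathcal H$ such that
$\|f\|\le K\sqrt L$ and $\|u-f\|_{B(b,r)}\le(10r+\eps)\sqrt L$. Let
$\chi\in C_0^\infty(B(b,r))$ be a translate of a fixed cutoff with values in $[0,1]$,
equal to $1$ on $B(b,r/2)$. Then
$$
1\le\langle\chi u,u\rangle\le|\langle\chi u,f\rangle|+\tfrac12
=|\langle\Db^*(\chi u),Sf\rangle|+\tfrac12 .
$$
The functions $\Db^*(\chi u)$ are bounded in $L^2$ and their supports tend to infinity,
so they tend weakly to $0$. By (3), the functions $Sf$ stay in a compact set. Hence the
last scalar product tends to $0$, a contradiction.
\end{proof}

\begin{rem}
The assumption on $s_q$ in Theorem \ref{several}(2) cannot be dropped. For
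$\varphi=|z_1|^4+|z_2|^4$ we have $-\Delta_A\ge\Delta\varphi\to\infty$, so
$-\Delta+W_\varphi$ has compact resolvent, whereas $S$ is not compact
\cite[Section 6]{HH}. For $q<n$ and arbitrary Levi eigenvalues we leave open the problem
of a criterion in terms of $\varphi$ alone. The recent example \cite{WYZ} of a compact
$\db$-Neumann operator on a domain in $\C^3$ with an analytic disc in its boundary
suggests that it is delicate.
\end{rem}

\end{document}
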